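\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\vk}{{\boldsymbol k}}
\newcommand{\Sn}{\mathfrak{S}}
\DeclareMathOperator{\Quot}{Quot}
\DeclareMathOperator{\Filt}{Filt}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\td}{td}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Cok}{Cok}
\newcommand{\pf}{\noindent{\bf Proof}\hspace{.1in}}
\newcommand{\qed}{\hfill\mbox{\rule{1.2mm}{3mm}}\medskip}

\newtheorem{thm}{Theorem}[section]
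\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rem}[thm]{Remark}

\begin{document}

\title{The cohomology ring of the quot schemes\\ of points on a surface}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $E$ be a vector bundle of rank $r$ on a smooth complex projective surface. The scheme $\Quot(E,n)$ of its quotients of length $n$ is singular as soon as $r\geq 2$ and $n\geq 2$, and its Betti numbers were found only recently. We determine its rational cohomology ring, for every surface, every $E$ and every $n$. The ring is generated by the K\"unneth components of the first $n+2$ Chern classes of the universal quotient. We give a monomial basis and a complete set of relations. The leading terms of the relations have a closed form, and they present an associated graded ring which depends only on $r$, $n$ and the cohomology ring of the surface.

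The proof uses the schemes of complete filtrations of a quotient. They are towers of zero loci in projective space bundles, so the integrals over them are iterated residues. We evaluate the top terms of these residues by Lagrange inversion.
\end{abstract}

\section{Introduction}

Let $S$ be a connected smooth complex projective surface, and let $E$ be a vector bundle of rank $r\geq 1$ on $S$. For $n\geq 1$, we write $\Quot(E,n)$ for the quot scheme of the zero-dimensional quotients of $E$ of length $n$. All cohomology groups have rational coefficients.

When $r=1$, it is the Hilbert scheme of points, which is smooth. Its cohomology ring is generated by tautological classes (Li, Qin and Wang \cite{lqw1}, \cite{lqw2}), and the product was described by Lehn and Sorger \cite{ls2} and by Costello and Grojnowski \cite{cg}. The quot schemes of points on a curve are smooth in every rank. Their cohomology rings were studied by Mochizuki \cite{moc}, Marian and Negu\c t \cite{mn}, and Jindal and Lim \cite{jl}.

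On a surface, $\Quot(E,n)$ is singular for $r\geq2$ and $n\geq 2$. Mozgovoy \cite{moz} computed its class in the Grothendieck ring, and asked whether its cohomology is pure. Jindal, Kaushik, Monavari, Ricolfi and Schlegel Mejia \cite{jkmrs} recently proved the purity and obtained the Betti and Hodge numbers. They also proved Kirwan surjectivity for the Borel--Moore homology. Because Poincar\'e duality fails, that statement does not provide generators of the cohomology ring. As far as we know, both the generation by tautological classes and the determination of the relations have been open for $r\geq 2$. We settle the two problems in this paper.

\medskip

Let $\cF$ be the universal quotient on $\Quot(E,n)\times S$, and let $q_1$, $q_2$ be the projections. Let $\Lambda$ be the graded commutative $\Q$-algebra generated by symbols $P_k(\gamma)$ of degree $2k+\deg\gamma$, where $k\geq 0$ and $\gamma\in H^*(S)$. The only relations are the linearity in $\gamma$ and $P_0(1)=n$. The tautological classes give a ring morphism
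\begin{equation}\label{eq:tau}
 \tau:\Lambda\longrightarrow H^*(\Quot(E,n)),\qquad
 P_k(\gamma)\longmapsto
 k!\,q_{1*}\Bigl(\bigl(\ch(\cF)\,q_2^*\td(S)\bigr)_{k+2}\cdot q_2^*\gamma\Bigr),
\end{equation}
where the subscript $k+2$ denotes the component in $H^{2k+4}$. We put
\[
 m(k):=\lfloor k/r\rfloor+1.
\]
For a list $\alpha=((h_1,\gamma_1),\ldots,(h_s,\gamma_s))$ with homogeneous $\gamma_a$, we put
\[
 P_\alpha:=\prod_{a=1}^sP_{h_a}(\gamma_a),\qquad
 |\alpha|:=\sum_{a=1}^s h_a,\qquad
 w(\alpha):=\sum_{a=1}^s m(h_a).
\]
We call $|\alpha|$ the order and $w(\alpha)$ the weight. For a non-empty subset $B\subset\{1,\ldots,s\}$, we put
\[
 h_B:=\sum_{a\in B}h_a,\quad
 m_B:=\sum_{a\in B}m(h_a),\quad
 \gamma_B:=\prod_{a\in B}\gamma_a,\quad
 \mu(B):=\prod_{i=1}^{|B|-1}(i-m_B).
\]
The answer is expressed by the following elements of $\Lambda$:
\begin{equation}\label{eq:X}
 X_\alpha:=\sum_{\Pi}\epsilon(\Pi)\prod_{B\in\Pi}\mu(B)\,P_{h_B}(\gamma_B).
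\end{equation}
Here $\Pi$ runs over the set partitions of $\{1,\ldots,s\}$, and $\epsilon(\Pi)$ is the Koszul sign of the corresponding reordering of $\gamma_1,\ldots,\gamma_s$.

Let $\cA$ be the set of lists which indexes the monomial basis of $\Lambda$ attached to a basis of $H^*(S)$ (the subsection \ref{sub:sets}). Let $F_hH^*(\Quot(E,n))$ be the span of the classes $\tau(P_\alpha)$ with $|\alpha|\leq h$.

\begin{thm}\label{thm:main}
The following holds for every $S$, $E$ and $n$.
\begin{enumerate}
\item The morphism $\tau$ is surjective. More precisely, the K\"unneth components of $c_i(\cF)$ $(i\leq n+2)$ generate the ring $H^*(\Quot(E,n))$.
\item The classes $\tau(P_\alpha)$ with $\alpha\in\cA$ and $w(\alpha)\leq n$ form a basis.
\item The elements $X_\alpha$ with $\alpha\in\cA$ and $w(\alpha)>n$ span an ideal of $\Lambda$, and
\[
 \Gr^F H^*(\Quot(E,n))\simeq\Lambda\big/\bigl(X_\alpha\,\big|\,w(\alpha)>n\bigr).
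\]
\item The kernel of $\tau$ has the basis
\[
 \sum_{i=0}^{|\alpha|}(-\sigma N)^i(X_\alpha)\qquad(\alpha\in\cA,\ w(\alpha)>n).
\]
Here $\sigma N$ is an operator on $\Lambda$ which lowers the order. It is given by the explicit residues in the subsections {\rm\ref{sub:residue}} and {\rm\ref{sub:relations}}.
\end{enumerate}
\end{thm}

We explain the method. Let $\Filt(E,n)$ be the complete filt scheme, which parametrizes the chains $E=\cK_0\supset\cK_1\supset\cdots\supset\cK_n$ with quotients of length one. The pull back of a tautological class is a symmetric polynomial in the first Chern classes of these quotients. For curves, Mochizuki \cite{moc} used this splitting principle, and the filtration by the polynomial degree, to describe the cohomology ring. There the filt scheme is a tower of projective space bundles, and the size of the cohomology is controlled by a torus action on a smooth variety.

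For a surface, each step of the tower is only a zero locus in a projective space bundle. We can still integrate along it. When two consecutive quotients have the same support, one of the equations is superfluous, and removing it gives new integrals. These correspondences and their residue formulas are due to Negu\c t \cite{ne1}, \cite{ne2}, in the setting of moduli spaces of sheaves. (See also Baranovsky \cite{ba}.) In the section \ref{sec:integral}, we construct them on the quot scheme. The main calculation is Proposition \ref{prop:top}. It says that the top terms of the integrals are dual to the elements $X_\alpha$.

In the section \ref{sec:ring}, we show that the integrals detect every cohomology class. This is checked on the stalks over the symmetric product, as in the work of de Cataldo and Migliorini \cite{dcm} for $r=1$. In particular we recover the decomposition of the direct image in \cite{jkmrs}, whose results we do not use. Apart from standard tools, the only input is the total Betti number of the punctual quot scheme, due to Nakajima and Yoshioka.

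In the section \ref{sec:last}, we describe the punctual quot scheme, for which the relations $X_\alpha$ hold without correction terms. We also give the stable ranges in $n$ and $r$.

\section{Preliminary}

\subsection{Notation}

\begin{itemize}
\item We put $[1,n]:=\{1,\ldots,n\}$. The symmetric group is $\Sn_n$, and $S^{(n)}:=S^n/\Sn_n$.
\item For $\gamma\in H^*(S)$, its pull back from the $b$-th factor of $S^l$ is denoted by $\gamma^{(b)}$.
\item $\PP(V)$ is the space of the rank one quotients of a coherent sheaf $V$.
\item For a Laurent series in $u^{-1}$, the coefficient of $u^{-1}$ is denoted by $\Res_u$.
\item For a virtual vector bundle $K$ of rank $\rho$, we put
$c(K;u):=\sum_i(-1)^ic_i(K)\,u^{\rho-i}$.
It is multiplicative in $K$, and $c(K\otimes L;u)=c(K;u-c_1(L))$ for a line bundle $L$.
\item Let $\Delta$ be the diagonal of $S\times S$. We put $\zeta(z):=c(\cO_\Delta;z)$. The Riemann--Roch theorem without denominators (\cite[15.3]{ful}) gives
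\[
 \zeta(z)=1-\Delta_*\Bigl(\frac{1}{z^2+c_1(S)z+c_2(S)}\Bigr)\in H^*(S\times S)[z^{-1}].
\]
\end{itemize}

\subsection{Some sets}\label{sub:sets}

\subsubsection{The set $\cA$}

We fix a homogeneous basis $\cB$ of $H^*(S)$ containing $1$, and a total order on $\Z_{\geq0}\times\cB$. Let $\cA$ be the set of the finite non-increasing lists of pairs $(h,\gamma)\in\Z_{\geq0}\times\cB$ which satisfy the following conditions:
\begin{itemize}
\item The pair $(0,1)$ does not occur.
\item No pair with $\gamma$ of odd degree is repeated.
\end{itemize}
The empty list is allowed. Then $\{P_\alpha\,|\,\alpha\in\cA\}$ is a basis of $\Lambda$. The order gives a grading of $\Lambda$, and $X_\alpha$ is homogeneous of order $|\alpha|$. We put $\cA(n):=\{\alpha\in\cA\,|\,w(\alpha)\leq n\}$.

\begin{lem}\label{lem:triangular}
The set $\{X_\alpha\,|\,\alpha\in\cA\}$ is a basis of $\Lambda$. The sets $\{X_\alpha\,|\,\alpha\in\cA(n)\}$ and $\{P_\alpha\,|\,\alpha\in\cA(n)\}$ span the same subspace.
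\end{lem}
\pf
In (\ref{eq:X}), the partition into singletons contributes $P_\alpha$. For any other partition, we expand each $\gamma_B$ in the basis $\cB$. We obtain a linear combination of $P_\beta$, where $\beta\in\cA$ has fewer entries than $\alpha$. We also have $w(\beta)\leq w(\alpha)$, because $m(k+k')\leq m(k)+m(k')$. Both claims follow by induction on the number of entries.
\qed

\subsubsection{The set $\cP(n)$ and the space $T$}

We put
\[
 \cP(n):=\Bigl\{\vk=(k_1,\ldots,k_l)\,\Big|\,
 l\geq 1,\ k_1\geq\cdots\geq k_l\geq0,\ \sum_{b=1}^l m(k_b)=n\Bigr\}.
\]
The entries $0$ are counted. Every $k\geq 0$ is uniquely written as $(m-1)r+j$ with $m\geq1$ and $0\leq j<r$, and then $m=m(k)$. Hence $\cP(n)$ is in bijection with the set of the $r$-tuples of partitions of total size $n$.

For $\vk\in\cP(n)$, we put $|\vk|:=\sum k_b$. Let $l=l(\vk)$ be its length, and let $\St(\vk)\subset\Sn_l$ be its stabilizer. We divide $[1,n]$ into consecutive intervals $I_1,\ldots,I_l$ with $|I_b|=m(k_b)$, which we call the blocks. The first element of $I_b$ is denoted by $i_b$. If $i\in I_b$, we put $b(i):=b$. We also put
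\[
 e(k):=m(k)\,r-1-k\geq 0.
\]
We introduce the vector space
\[
 T:=\bigoplus_{\vk\in\cP(n)}H^*(S^{l(\vk)})^{\St(\vk)}[-2|\vk|].
\]
The summand for $\vk$ is said to have order $|\vk|$.

Let $\alpha=((h_a,\gamma_a))_{a\in[1,s]}$ be an element of $\cA(n)$. We add $n-w(\alpha)$ zeros to $(h_1,\ldots,h_s)$ and reorder the entries. This gives an element $\vk(\alpha)=(k_1,\ldots,k_l)$ of $\cP(n)$. In the corresponding summand of $T$, we put
\[
 t_\alpha:=\sum_f\ \prod_{a=1}^s\gamma_a^{(f(a))},
\]
where $f$ runs over the injections $[1,s]\to[1,l]$ such that $k_{f(a)}=h_a$ for all $a$. Up to non-zero factors, these are the non-zero $\St(\vk)$-symmetrizations of the tensor products of elements of $\cB$, each taken once. Thus $\{t_\alpha\,|\,\alpha\in\cA(n)\}$ is a basis of $T$.

\subsection{Quot schemes and filt schemes}

\subsubsection{The punctual quot scheme}

Let $\pi:\Quot(E,n)\to S^{(n)}$ be the proper map which sends a quotient to its support cycle. Let $\Quot_0(r,n)$ be the variety of the quotients of $\cO_{\mathbb{A}^2}^{\oplus r}$ of length $n$ supported at the origin. For distinct points $z_\nu$ of $S$, the fiber of $\pi$ over $\sum n_\nu z_\nu$ is homeomorphic to $\prod_\nu\Quot_0(r,n_\nu)$. We use the following result.

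\begin{prop}[Nakajima and Yoshioka {\cite[\S3]{ny}}]\label{prop:ny}
The variety $\Quot_0(r,n)$ is homotopy equivalent to the moduli space $M(r,n)$ of the framed torsion free sheaves on $\PP^2$ with rank $r$ and $c_2=n$. The sum of its Betti numbers is the number of the $r$-tuples of partitions of total size $n$.
\end{prop}

In our notation, $\dim H^*(\Quot_0(r,n))=|\cP(n)|$.

\subsubsection{The complete filt scheme}

The scheme $\Filt(E,n)$ carries the universal chain
\[
 q_2^*E=\cK_0\supset\cK_1\supset\cdots\supset\cK_n
\]
on $\Filt(E,n)\times S$. The quotient $\cK_{i-1}/\cK_i$ is a line bundle $\cL_i$ on the graph of a morphism $x_i:\Filt(E,n)\to S$. We have the morphism $\Psi:\Filt(E,n)\to\Quot(E,n)$ given by $q_2^*E/\cK_n$.

An element of $H^*(S^n)[u_1,\ldots,u_n]$ gives a class on $\Filt(E,n)$, by the pull back along $(x_1,\ldots,x_n)$ and the substitution $u_i=c_1(\cL_i)$. We use the same letter for the polynomial and for the class. Let us consider the ring morphism
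\[
 \iota:\Lambda\longrightarrow H^*(S^n)[u_1,\ldots,u_n],\qquad
 P_k(\gamma)\longmapsto\sum_{i=1}^n\gamma^{(i)}u_i^k.
\]

\begin{lem}\label{lem:pullback}
For $f\in\Lambda$, we have $\Psi^*\tau(f)=\iota(f)$ in $H^*(\Filt(E,n))$.
\end{lem}
\pf
The sheaf $\cF$ is flat over $\Quot(E,n)$. Hence it has a finite locally free resolution, and its Chern character is compatible with the base change. On $\Filt(E,n)\times S$, we have
\begin{equation}\label{eq:Kclass}
 \cK_i=q_2^*E-\sum_{a\leq i}\cL_a\otimes(x_a\times\mathrm{id})^*\cO_\Delta
\end{equation}
in the $K$-group of vector bundles. The Grothendieck--Riemann--Roch theorem gives $\ch(\cO_\Delta)\,q_2^*\td(S)=[\Delta]$. Thus the pull back of $q_{1*}(\ch(\cF)\,q_2^*(\td(S)\gamma))$ is $\sum_i e^{u_i}x_i^*\gamma$. The claim follows from (\ref{eq:tau}).
\qed

\section{Some integrals over the filt schemes}\label{sec:integral}

\subsection{Preliminary}

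Let $Y$ be a projective scheme, which may be singular. Let $W\to V$ be a morphism of vector bundles on $Y$. We put
\[
 Z:=\PP\bigl(\Cok(W\to V)\bigr),\qquad d:=\rank V-\rank W-1,
\]
and denote the projection by $g:Z\to Y$. The inclusion $i:Z\to\PP(V)$ identifies $Z$ with the zero scheme of a section of $W^\vee\otimes\cO(1)$. The pull back of the Thom class by this section is an element of
\[
 H^{2\rank W}\bigl(\PP(V),\PP(V)-Z\bigr)
 =\mathrm{Hom}\bigl(i_*\Q_Z,\Q_{\PP(V)}[2\rank W]\bigr).
\]
We compose it with the integration along the fibers of $\PP(V)\to Y$, and obtain
\[
 \tr:Rg_*\Q_Z\longrightarrow\Q_Y[-2d].
\]
No assumption on the dimension of $Z$ is needed. The construction commutes with the base change in $Y$.

The Euler class of $W^\vee\otimes\cO(1)$ is $c(W;u)$, where $u=c_1(\cO(1))$. The integral of a polynomial $f(u)$ along $\PP(V)\to Y$ is $\Res_u(f(u)/c(V;u))$. Therefore we have the following, for $f\in H^*(Y)[u]$:
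\begin{equation}\label{eq:trace}
 \tr\bigl(f(u)\bigr)=\Res_u\frac{f(u)}{c(V-W;u)}.
\end{equation}

\subsection{An inductive description}

We fix $\vk=(k_1,\ldots,k_l)\in\cP(n)$. Let $S^l\to S^n$ be the embedding whose $i$-th component is the $b(i)$-th projection. We denote this component by $x_i:S^l\to S$. We put
\[
 Z_\vk:=\Filt(E,n)\times_{S^n}S^l.
\]
Let $Z_i$ be the scheme over $S^l$ of the chains $\cK_0\supset\cdots\supset\cK_i$ such that $\cK_{a-1}/\cK_a$ is a line bundle $\cL_a$ on the graph of $x_a$. We have the tower
\[
 Z_\vk=Z_n\longrightarrow Z_{n-1}\longrightarrow\cdots\longrightarrow Z_0=S^l.
\]
Let $\Gamma:Z_{i-1}\to Z_{i-1}\times S$ be the graph of $x_i$. By definition, $Z_i=\PP(\Gamma^*\cK_{i-1})$.

The sheaf $\cK_{i-1}$ is flat over $Z_{i-1}$. Its fibers are torsion free sheaves on a smooth surface, so they have homological dimension at most one. Hence we can choose a resolution by vector bundles:
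\[
 0\longrightarrow\widetilde W_i\longrightarrow\widetilde V_i\longrightarrow\cK_{i-1}\longrightarrow0.
\]
We put $W_i:=\Gamma^*\widetilde W_i$ and $V_i:=\Gamma^*\widetilde V_i$. Then $\Gamma^*\cK_{i-1}=\Cok(W_i\to V_i)$, and $\rank V_i-\rank W_i=r$.

\begin{lem}\label{lem:reduced}
Assume that $i-1$ and $i$ are in the same block. Then $W_i$ has a line subbundle isomorphic to $\cL_{i-1}\otimes x_i^*K_S$, which is mapped to zero in $V_i$.
\end{lem}
\pf
Since $x_{i-1}=x_i$, we have the following exact sequence on $Z_{i-1}\times S$:
\[
 0\longrightarrow\cK_{i-1}\longrightarrow\cK_{i-2}\longrightarrow\Gamma_*\cL_{i-1}\longrightarrow0.
\]
The embedding $\Gamma$ is regular with the conormal bundle $x_i^*\Omega_S^1$. Thus $L_2\Gamma^*\Gamma_*\cL_{i-1}=\cL_{i-1}\otimes x_i^*K_S$. We obtain the connecting morphism
\[
 \cL_{i-1}\otimes x_i^*K_S\longrightarrow L_1\Gamma^*\cK_{i-1}=\Ker(W_i\to V_i)\subset W_i.
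\]
The three sheaves in the sequence are flat over $Z_{i-1}$. Hence this morphism to $W_i$ commutes with the restriction to a closed point of $Z_{i-1}$. Over such a point, its kernel is a quotient of $\mathrm{Tor}_2^{\cO_S}(\cK_{i-2},\cO_{x_i})$. This group vanishes, because $\cK_{i-2}$ is torsion free. So the morphism is injective on every fiber.
\qed

If $i$ is the first element of a block, we put $W_i':=W_i$. Otherwise we put $W_i':=W_i/(\cL_{i-1}\otimes x_i^*K_S)$. In both cases $Z_i=\PP(\Cok(W_i'\to V_i))$. We obtain a trace for $Z_i\to Z_{i-1}$, with $d=r-1$ in the first case and $d=r$ in the second case. The sum of these numbers over the block $I_b$ is $m(k_b)r-1=k_b+e(k_b)$.

Let $g_\vk:Z_\vk\to S^l$ be the projection. We multiply by $\prod_b c_1(\cL_{i_b})^{e(k_b)}$, and then apply the $n$ traces. This gives a morphism
\begin{equation}\label{eq:trk}
 \tr_\vk:Rg_{\vk*}\Q_{Z_\vk}\longrightarrow\Q_{S^l}[-2|\vk|].
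\end{equation}

\subsection{The residue formula}\label{sub:residue}

For $i\in[1,n]$, we define $G_i\in H^*(S^l)[u_1,\ldots,u_{i-1}]((u_i^{-1}))$ as follows:
\[
 G_i:=\frac{\prod_{a<i}(x_a,x_i)^*\zeta(u_i-u_a)}{c(x_i^*E;u_i)}\times
 \begin{cases}
 1&(i=i_{b(i)}),\\[2pt]
 \bigl(u_i-u_{i-1}+x_i^*c_1(S)\bigr)^{-1}&(i\neq i_{b(i)}).
 \end{cases}
\]
For $f\in H^*(S^n)[u_1,\ldots,u_n]$, we put
\begin{equation}\label{eq:J}
 J_\vk(f):=\Res_{u_1}G_1\Res_{u_2}G_2\cdots\Res_{u_n}G_n\cdot
 f|_{S^l}\cdot\prod_{b=1}^lu_{i_b}^{e(k_b)}\ \in H^*(S^l).
\end{equation}
Each $\Res$ acts on everything to its right, and yields a polynomial in the remaining variables.

We define $J_\vk^0$ by the same formula, with $G_i$ replaced by
\[
 G_i^0:=\begin{cases}
 u_i^{-r}&(i=i_{b(i)}),\\
 u_i^{-r}(u_i-u_{i-1})^{-1}&(i\neq i_{b(i)}).
 \end{cases}
\]
The series $G_i^0$ is the part of $G_i$ with the highest total degree in $u_1,\ldots,u_i$. It is also the restriction of $G_i$ to any point of $S^l$.

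\begin{lem}\label{lem:residue}
\mbox{}
\begin{enumerate}
\item For $f\in H^*(S^n)[u_1,\ldots,u_n]$, we have $\tr_\vk(f|_{Z_\vk})=J_\vk(f)$.
\item For $x\in S^l$, the stalk of $\tr_\vk$ is a map $H^*(g_\vk^{-1}(x))\to\Q$. It sends the class of $f\in\Q[u_1,\ldots,u_n]$ to $J^0_\vk(f)$.
\item Let $f$ be homogeneous of total degree $h$ in $u_1,\ldots,u_n$. Then $J_\vk(f)=0$ if $h<|\vk|$, and $J_\vk(f)=J_\vk^0(f)$ if $h=|\vk|$. Moreover $J^0_\vk(f)=0$ if $h\neq|\vk|$.
\end{enumerate}
\end{lem}
\pf
We pull back (\ref{eq:Kclass}) by $\Gamma$, and obtain
\[
 V_i-W_i=x_i^*E-\sum_{a<i}\cL_a\otimes(x_a,x_i)^*\cO_\Delta
\]
in the $K$-group of vector bundles on $Z_{i-1}$. Together with the definition of $W_i'$, this gives $G_i=c(V_i-W_i';u_i)^{-1}$. We use (\ref{eq:trace}) $n$ times and obtain the first claim. The traces commute with the base change to $x$, so the same calculation gives the second claim.

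The operator $\Res_{u_i}G_i^0$ lowers the total degree in $u$ exactly by $r-1$ if $i$ is the first element of its block, and exactly by $r$ otherwise. The other terms of $G_i$ lower it strictly more. The sum of these numbers, minus $\sum e(k_b)$, is $|\vk|$. This proves the third claim.
\qed

Let $\mathrm{av}_\vk$ denote the average over $\St(\vk)$. We put
\[
 J:=\bigl(\mathrm{av}_\vk\circ J_\vk\circ\iota\bigr)_{\vk\in\cP(n)},\qquad
 J^0:=\bigl(\mathrm{av}_\vk\circ J^0_\vk\circ\iota\bigr)_{\vk\in\cP(n)},\qquad
 N:=J-J^0.
\]
They are linear maps from $\Lambda$ to $T$. By Lemma \ref{lem:residue}, $J^0$ preserves the order, and $N$ strictly lowers it.

\subsection{Calculation}

\subsubsection{One block}

Let $k=(m-1)r+j$ with $0\leq j<r$. Let $y_k:\Q[u_1,\ldots,u_m]\to\Q$ be the functional $J^0_{(k)}$ for the one-term sequence $(k)\in\cP(m)$. We extend it linearly to the coefficients in any commutative $\Q$-algebra $A$.

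\begin{lem}\label{lem:weierstrass}
Let $\eta_0,\eta_1,\ldots$ be elements of $A$, almost all of which are zero. Let $\varphi$ be a unit of $A[u]$ such that
\begin{equation}\label{eq:phi}
 \varphi=\sum_{h\geq0}\eta_h\,u^h\,\varphi^{1-m(h)}.
\end{equation}
Then $y_k\bigl(\varphi(u_1)\cdots\varphi(u_{m(k)})\bigr)=\eta_k$ for every $k\geq0$.
\end{lem}
\pf
For $f\in A[u]$, let $Df$ be the polynomial part of $u^{-r}f$. We have
\[
 \Res_{u_i}\frac{f(u_i)}{u_i^r(u_i-u_{i-1})}=(Df)(u_{i-1}).
\]
Since $e(k)=r-1-j$, the last residue in (\ref{eq:J}) takes the coefficient of $u_1^j$. Thus the left hand side of the claim is the coefficient of $u^j$ in $(\varphi D)^{m-1}\varphi$.

For $i\geq1$, we put
\[
 \rho_i:=\sum_{a=0}^{r-1}\eta_{(i-1)r+a}\,u^{a},\qquad
 f_i:=\sum_{i'\geq i}\rho_{i'}\cdot(u^r/\varphi)^{i'-i}.
\]
The equation (\ref{eq:phi}) says $f_1=\varphi$. We have $f_i=\rho_i+u^r\varphi^{-1}f_{i+1}$ and $\deg\rho_i<r$. Hence $\varphi\,Df_i=f_{i+1}$, and so $(\varphi D)^{m-1}\varphi=f_m$. Its coefficient of $u^j$ is that of $\rho_m$, which is $\eta_k$.
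\qed

Let $\beta=(h_1,\ldots,h_s)$ be a list of non-negative integers. Given a finite set of variables $u_i$, we put $p_h:=\sum_iu_i^h$ and
\[
 \xi_\beta:=\sum_\Pi\prod_{B\in\Pi}\mu(B)\,p_{h_B}.
\]
This is the formula (\ref{eq:X}) with all $\gamma_a$ equal to $1$. We put $\xi_\emptyset:=1$.

\begin{lem}\label{lem:oneblock}
We regard $\xi_\beta$ as a polynomial in $m(k)$ variables. Then
\[
 y_k(\xi_\beta)=\begin{cases}
 1&(\beta=(k),\ \mbox{or $\beta=\emptyset$ and $k=0$}),\\
 0&(\mbox{otherwise}).
 \end{cases}
\]
\end{lem}
\pf
We put $A:=\Q[z_1,\ldots,z_s]/(z_1^2,\ldots,z_s^2)$, $z_B:=\prod_{a\in B}z_a$, and
\[
 H(v):=\sum_{a=1}^sz_a\,u^{h_a}(1+v)^{1-m(h_a)}.
\]
By iteration, the equation $v=H(v)$ has a unique solution in the nilpotent ideal of $A[u]$ generated by the $z_a$. Then $\varphi:=1+v$ is a unit. It satisfies (\ref{eq:phi}) with
\[
 \eta_k=\delta_{k,0}+\sum_{h_a=k}z_a.
\]
By the Lagrange inversion formula (\cite[Corollary 5.4.3]{st}), the part of $\log\varphi$ of degree $t\geq 1$ in the $z_a$ is the coefficient of $v^{t-1}$ in $t^{-1}(1+v)^{-1}H(v)^t$, where $v$ is now an indeterminate. If $|B|=t$, the coefficient of $z_B$ in $H(v)^t$ is $t!\,u^{h_B}(1+v)^{t-m_B}$. Hence the coefficient of $z_B$ in $\log\varphi$ is
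\[
 (t-1)!\binom{t-1-m_B}{t-1}u^{h_B}=\mu(B)\,u^{h_B}.
\]
Therefore
\[
 \prod_i\varphi(u_i)=\exp\Bigl(\sum_{B\neq\emptyset}z_B\,\mu(B)\,p_{h_B}\Bigr).
\]
The coefficient of $z_1\cdots z_s$ in the right hand side is $\xi_\beta$. By Lemma \ref{lem:weierstrass}, $y_k(\xi_\beta)$ is the coefficient of $z_1\cdots z_s$ in $\eta_k$.
\qed

\subsubsection{The general case}

\begin{prop}\label{prop:top}
For $\alpha\in\cA$, we have
\[
 J^0(X_\alpha)=\begin{cases}t_\alpha&(w(\alpha)\leq n),\\ 0&(w(\alpha)>n).\end{cases}
\]
\end{prop}
\pf
Let $\alpha=((h_a,\gamma_a))_{a\in[1,s]}$ and $\vk=(k_1,\ldots,k_l)\in\cP(n)$. Let $u_{I_b}$ denote the set of the variables in the block $I_b$. We have
\[
 \iota(P_h(\gamma))|_{S^l}=\sum_{b=1}^l\gamma^{(b)}\,p_h(u_{I_b}).
\]
We substitute this into (\ref{eq:X}) and expand. A term is given by a set partition $\Pi$ with a map $\Pi\to[1,l]$. Equivalently, it is given by a map $f:[1,s]\to[1,l]$ with a set partition of each fiber of $f$. The sign $\epsilon(\Pi)$ puts the classes $\gamma_a$ back in the original order. We put $\beta(f,b):=(h_a)_{a\in f^{-1}(b)}$, and obtain
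\[
 \iota(X_\alpha)|_{S^l}=\sum_f\ \prod_{a=1}^s\gamma_a^{(f(a))}\prod_{b=1}^l\xi_{\beta(f,b)}(u_{I_b}).
\]
Each $G_i^0$ has rational coefficients and involves only the variables of one block. Hence
\begin{equation}\label{eq:blocks}
 J_\vk^0(\iota(X_\alpha))=\sum_f\ \prod_{a=1}^s\gamma_a^{(f(a))}\prod_{b=1}^ly_{k_b}(\xi_{\beta(f,b)}).
\end{equation}
By Lemma \ref{lem:oneblock}, the last product is $1$ if $f$ satisfies the following conditions, and it is $0$ otherwise:
\begin{itemize}
\item $f$ is injective, and $k_{f(a)}=h_a$ for every $a$.
\item $k_b=0$ for every $b$ outside the image of $f$.
\end{itemize}
Such an $f$ exists only if $w(\alpha)\leq n$ and $\vk=\vk(\alpha)$. In that case the first condition implies the second, and (\ref{eq:blocks}) is $t_\alpha$. It is already $\St(\vk)$-invariant.
\qed

We record the case in which all $\gamma_a$ are $1$. It holds for every value of $n$.

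\begin{cor}\label{cor:scalar}
Let $\beta$ be a partition, i.e., a non-increasing list of positive integers, and let $\vk\in\cP(n)$. Then $J^0_\vk(\xi_\beta(u_1,\ldots,u_n))$ is a positive integer if $\beta$ is the list of the non-zero entries of $\vk$, and it is $0$ otherwise.\qed
\end{cor}

\section{The structure of the cohomology ring}\label{sec:ring}

\subsection{The integrals detect all classes}

For $\vk\in\cP(n)$, let $\kappa_\vk:S^l\to S^{(n)}$ be the finite map $(z_b)\mapsto\sum m(k_b)z_b$. It is $\St(\vk)$-invariant, and $\pi\circ\Psi=\kappa_\vk\circ g_\vk$ on $Z_\vk$. We compose the pull back to $Z_\vk$, the trace (\ref{eq:trk}) and the average:
\[
 R\pi_*\Q\longrightarrow\kappa_{\vk*}Rg_{\vk*}\Q\longrightarrow
 \kappa_{\vk*}\Q[-2|\vk|]\longrightarrow(\kappa_{\vk*}\Q)^{\St(\vk)}[-2|\vk|].
\]
We take the sum over $\vk$, and obtain the following morphism in the derived category of sheaves on $S^{(n)}$:
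\begin{equation}\label{eq:sheaf}
 R\pi_*\Q\longrightarrow\bigoplus_{\vk\in\cP(n)}(\kappa_{\vk*}\Q)^{\St(\vk)}[-2|\vk|].
\end{equation}
Let $\Phi:H^*(\Quot(E,n))\to T$ be the induced map of the hypercohomology groups. By Lemma \ref{lem:pullback} and Lemma \ref{lem:residue}, we have
\begin{equation}\label{eq:PhiJ}
 \Phi\circ\tau=J.
\end{equation}
It is proved in \cite{jkmrs} that the two sides of (\ref{eq:sheaf}) are isomorphic. We need this particular morphism to be an isomorphism.

\begin{prop}\label{prop:iso}
The morphism {\rm(\ref{eq:sheaf})} is an isomorphism. In particular, $\Phi$ is bijective.
\end{prop}
\pf
It is enough to compare the stalks at a point $z=\sum_\nu n_\nu z_\nu$, where the $z_\nu$ are distinct. By the proper base change, the total cohomology of the stalk of the left hand side is $H^*(\pi^{-1}(z))$. Its dimension is $\prod_\nu|\cP(n_\nu)|$ by Proposition \ref{prop:ny}.

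A point $x$ of $\kappa_\vk^{-1}(z)$ assigns one of the points $z_\nu$ to each block. Let $\vk^\nu\in\cP(n_\nu)$ be the subsequence of $\vk$ formed by the blocks assigned to $z_\nu$. The correspondence $x\mapsto(\vk^\nu)_\nu$ gives a bijection
\[
 \coprod_{\vk\in\cP(n)}\kappa_\vk^{-1}(z)/\St(\vk)\simeq\prod_\nu\cP(n_\nu).
\]
Thus the stalk of the right hand side is the space of the functions on $\prod_\nu\cP(n_\nu)$. The two stalks have the same dimension, and it remains to show the surjectivity.

On $\pi^{-1}(z)$, the vector bundle $q_{1*}\cF$ is the direct sum of the bundles $U_\nu$ of the sections supported at $z_\nu$. For a partition $\beta$, let $\xi_\beta(U_\nu)$ be the polynomial $\xi_\beta$ evaluated at the Chern roots of $U_\nu$. On $g_\vk^{-1}(x)$, the bundle $U_\nu$ is filtered by the line bundles $\cL_i$ with $x_i=z_\nu$.

Take a partition $\beta^\nu$ for each $\nu$. We apply the second claim of Lemma \ref{lem:residue}, and use that $J^0_\vk$ is a product over the blocks. We see that the class $\prod_\nu\xi_{\beta^\nu}(U_\nu)$ is sent to the function
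\[
 (\vk^\nu)_\nu\longmapsto\prod_\nu J^0_{\vk^\nu}(\xi_{\beta^\nu}).
\]
An element of $\cP(n_\nu)$ is determined by its non-zero entries. Hence, by Corollary \ref{cor:scalar}, we obtain in this way a non-zero multiple of the characteristic function of each point of $\prod_\nu\cP(n_\nu)$.
\qed

\subsection{The basis and the relations}\label{sub:relations}

Let $\sigma:T\to\Lambda$ be the linear map given by $\sigma(t_\alpha):=X_\alpha$ for $\alpha\in\cA(n)$. It preserves the order. Hence $\sigma N$ and $N\sigma$ strictly lower the order.

\begin{thm}\label{thm:relations}
The morphism $\tau$ is surjective, and $\Ker\tau=\Ker J$. Each of the sets $\{\tau(X_\alpha)\,|\,\alpha\in\cA(n)\}$ and $\{\tau(P_\alpha)\,|\,\alpha\in\cA(n)\}$ is a basis of $H^*(\Quot(E,n))$. The following elements form a basis of $\Ker\tau$:
\[
 \widetilde X_\alpha:=\sum_{i=0}^{|\alpha|}(-\sigma N)^i(X_\alpha)\qquad(\alpha\in\cA-\cA(n)).
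\]
\end{thm}
\pf
Proposition \ref{prop:top} gives $J^0\sigma=\mathrm{id}$. Thus $J\sigma=\mathrm{id}+N\sigma$, which is invertible because $N\sigma$ is nilpotent. By (\ref{eq:PhiJ}) and Proposition \ref{prop:iso}, we have $\Ker\tau=\Ker J$, and $\tau\sigma=\Phi^{-1}J\sigma$ is bijective. This proves the surjectivity and gives the first basis. Lemma \ref{lem:triangular} gives the second.

We have $\Lambda=\sigma(T)\oplus\Ker J$, and the projection onto $\Ker J$ is $\mathrm{id}-\sigma(J\sigma)^{-1}J$. The elements $X_\alpha$ with $\alpha\in\cA-\cA(n)$ form a basis of a complement of $\sigma(T)$. So their projections form a basis of $\Ker J$. For such an $\alpha$, Proposition \ref{prop:top} gives $J(X_\alpha)=N(X_\alpha)$. Hence the projection of $X_\alpha$ is
\[
 X_\alpha-\sum_{i\geq0}\sigma(-N\sigma)^iN(X_\alpha)=\widetilde X_\alpha.
\]
\qed

The filtration $F$ is the image of the filtration of $\Lambda$ by the order. Hence $F_h\cdot F_{h'}\subset F_{h+h'}$, and we have a surjective ring morphism $\Lambda\to\Gr^FH^*(\Quot(E,n))$.

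\begin{cor}\label{cor:graded}
The kernel of this morphism has the basis $\{X_\alpha\,|\,\alpha\in\cA-\cA(n)\}$. In particular, the ring $\Gr^FH^*(\Quot(E,n))$ depends only on $r$, $n$ and the graded ring $H^*(S)$.
\end{cor}
\pf
The kernel is spanned by the components of the highest order of the elements of $\Ker\tau$. That component of $\widetilde X_\alpha$ is $X_\alpha$. Since the $X_\alpha$ are linearly independent, the component of the highest order of any linear combination of the $\widetilde X_\alpha$ is a linear combination of the corresponding $X_\alpha$.
\qed

\begin{rem}
{\rm The transpose of $\Phi$ gives a basis of the homology $H_*(\Quot(E,n))$. Its elements are obtained by applying the punctual correspondences of the lengths $m(k_1),\ldots,m(k_l)$ in succession. The existence of a basis of Nakajima type is raised in \cite[\S1.3]{jkmrs}, in connection with shifted Yangians. We do not study the algebra generated by these correspondences here.}
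\end{rem}

\subsection{The splitting principle and the generators}

Let $R$ be the invariant part of $H^*(S^n)[u_1,\ldots,u_n]$, where $\Sn_n$ permutes the factors of $S^n$ and the variables simultaneously.

\begin{thm}\label{thm:splitting}
The morphism $\Psi^*:H^*(\Quot(E,n))\to H^*(\Filt(E,n))$ is injective, and its image is the image of $R$. Thus $H^*(\Quot(E,n))$ is the quotient of $R$ by the ideal
\[
 \bigl\{f\in R\,\big|\,J_\vk(f)=0\ \mbox{for all }\vk\in\cP(n)\bigr\}.
\]
\end{thm}
\pf
By construction, $\Phi$ factors through $\Psi^*$. So Proposition \ref{prop:iso} implies the injectivity.

The space $R$ is spanned by the sums $\sum_f\prod_a\gamma_a^{(f(a))}u_{f(a)}^{h_a}$, where $f$ runs over the injections $[1,s]\to[1,n]$. Such a sum differs from $\iota(P_\alpha)$ by sums of the same kind with fewer factors. By induction, $\iota(\Lambda)=R$. Now Lemma \ref{lem:pullback} and the surjectivity of $\tau$ give the image of $\Psi^*$.

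Let $f\in R$. If its class on $\Filt(E,n)$ is zero, all $J_\vk(f)$ vanish by Lemma \ref{lem:residue}. The converse follows from $\Ker\tau=\Ker J$.
\qed

\begin{cor}\label{cor:generators}
The K\"unneth components of $c_i(\cF)$ $(i\leq n+2)$ generate $H^*(\Quot(E,n))$.
\end{cor}
\pf
Let $s_j$ be the $j$-th elementary symmetric polynomial in $u_1,\ldots,u_n$. It is a polynomial in $\iota(P_1(1)),\ldots,\iota(P_n(1))$. Each $u_i$ is a root of $\prod_a(u-u_a)$. Hence, for $k\geq n$, we have
\[
 \iota(P_k(\gamma))=\sum_{j=1}^n(-1)^{j-1}s_j\cdot\iota(P_{k-j}(\gamma)).
\]
Thus $R$ is generated by the $\iota(P_k(\gamma))$ with $k\leq n$. By Theorem \ref{thm:splitting}, the classes $\tau(P_k(\gamma))$ with $k\leq n$ generate $H^*(\Quot(E,n))$. By (\ref{eq:tau}), they are polynomials in the K\"unneth components of $c_i(\cF)$ with $i\leq n+2$.
\qed

The corresponding bound on a curve is $n+1$ (\cite{moc}). Theorem \ref{thm:relations}, Corollary \ref{cor:graded} and Corollary \ref{cor:generators} together prove Theorem \ref{thm:main}.

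\medskip
\noindent{\bf Example}\\
Let $E=\cO_S$ and $n=2$. Then $\cP(2)=\{(1),(0,0)\}$. The formula (\ref{eq:J}) gives
\[
 J(P_1(\gamma))=(\gamma,\,0),\qquad
 J(P_2(\gamma))=(-c_1(S)\gamma,\,-\Delta_*\gamma).
\]
A symmetric class $\delta\in H^*(S^2)=H^*(S)^{\otimes 2}$, regarded as an element of $R$, has the residues $(0,\delta)$. Hence the relation with the leading term $P_2(\gamma)$ is
\[
 \tau(P_2(\gamma))+\tau(P_1(c_1(S)\gamma))+\pi^*(\Delta_*\gamma)=0,
\]
where we identify $H^*(S^{(2)})$ with $H^*(S^2)^{\Sn_2}$. Its pull back by $\Psi$ is the usual relation on the blow up of $S\times S$ along the diagonal.

\section{The punctual quot scheme and the stable range}\label{sec:last}

Let $U$ be the tautological bundle of rank $n$ on $\Quot_0(r,n)$, whose fiber is the space of the sections of the quotient. For a partition $\beta=(h_1,\ldots,h_s)$, we put $w(\beta):=\sum m(h_a)$, and we regard $\xi_\beta$ as a polynomial in indeterminates $p_1,p_2,\ldots$.

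\begin{thm}\label{thm:punctual}
The assignment $p_k\mapsto k!\ch_k(U)$ gives a ring isomorphism
\[
 \Q[p_1,p_2,\ldots]\big/\bigl(\xi_\beta\,\big|\,w(\beta)>n\bigr)
 \simeq H^*(\Quot_0(r,n))\simeq H^*(M(r,n)).
\]
The monomials $p_{h_1}\cdots p_{h_s}$ with $w(\beta)\leq n$ form a basis.
\end{thm}
\pf
We use the stalk of (\ref{eq:sheaf}) at a point $n\cdot z$. By Proposition \ref{prop:iso}, it identifies $H^*(\Quot_0(r,n))$ with the space of the functions on $\cP(n)$. The class $\xi_\beta(U)$ is sent to the function $\vk\mapsto J_\vk^0(\xi_\beta)$. By Corollary \ref{cor:scalar}, these functions vanish for $w(\beta)>n$, and they form a basis for $w(\beta)\leq n$. Now we apply Lemma \ref{lem:triangular}, with $H^*(S)$ replaced by $\Q$.
\qed

For example, let $r=n=2$. We obtain the basis $1$, $p_1$, $p_1^2$, $p_2$, $p_3$. The relations $\xi_{(2,1)}$ and $\xi_{(1,1,1)}$ say $p_1p_2=2p_3$ and $p_1^3=4p_3$.

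\begin{rem}
{\rm The space $M(r,n)$ is smooth, and other descriptions of its cohomology ring are known. The generation by the classes $p_k$ is a case of \cite{mcn}. The ring is described by class functions on $\Sn_n$ for $r=1$ (\cite{ls1}, \cite{va}), and by the center of a cyclotomic Hecke algebra in general (\cite{svv}). For $r=1$, the role of Lagrange inversion in the class algebra was found by Macdonald \cite[I.7, Examples 24 and 25]{mac}.}
\end{rem}

We return to the surface $S$.

\begin{prop}
The morphism $\tau:\Lambda\to H^*(\Quot(E,n))$ is bijective in the cohomological degrees $i\leq n$. The morphism $R\to H^*(\Quot(E,n))$ is bijective in the degrees $i<2r$.
\end{prop}
\pf
If $(h,\gamma)\neq(0,1)$, we have $m(h)\leq2h+\deg\gamma$. Hence $w(\alpha)\leq\deg P_\alpha$ for $\alpha\in\cA$, and the first claim follows from Theorem \ref{thm:relations}.

The degree $i$ part of $R$ has a basis indexed by the lists $\alpha\in\cA$ with at most $n$ entries and $\deg P_\alpha=i$. If $\deg P_\alpha<2r$, every entry of $\alpha$ has $h_a<r$, and so $w(\alpha)$ is the number of the entries. Thus both sides have the same dimension in degree $i<2r$. The morphism is surjective by Theorem \ref{thm:splitting}, and the second claim follows.
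\qed

\end{document}
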